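\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\zz}{\mathsf{z}}
\newcommand{\ZZ}{\mathsf{Z}}
\newcommand{\dia}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title{On Merel's question about elliptic curves with cyclotomic $p$-torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $p\geq 59$ be a prime, and let $K$ be a number field totally ramified at $p$. We show that if an elliptic curve has all its $p$-torsion defined over $K$, then $[K:\Q]>p(p-1)/12$. It follows that an elliptic curve over $\Q(\mu_p)$ with rational $p$-torsion exists only for $p=2,3,5$. Work of Merel, Stein and others had established this for $p<1000$.
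\end{abstract}

\section*{Introduction}

Let $p$ be a prime, and let $E$ be an elliptic curve over a number field $K$ such that $E[p]\subset E(K)$. By the Weil pairing, $K$ contains $\Q(\mu_p)$. When $p\leq 5$ the modular curve $X(p)$ has genus $0$, and there are infinitely many examples with $K=\Q(\mu_p)$.

In \cite{merel}, Merel takes up the question of whether this can happen for larger $p$. He gives a criterion which can be tested one prime at a time. Together with work of Halberstadt, Merel and Stein \cite{merelstein}, and Rebolledo \cite{rebolledo}, it shows that
\begin{equation}
K\neq \Q(\mu_p)\qquad\text{if } 5<p<1000.
\label{eq:known}
\end{equation}
For large $p$, using a non-vanishing theorem of Kowalski and Michel, he shows that a counterexample has potentially good reduction above $p$. The later papers \cite{gl,ag} treat curves which are defined over a fixed number field.

The purpose of this note is to settle the question for every prime. The argument applies to any field $K$ totally ramified at $p$, and raises the lower bound $p-1$ on its degree to $p(p-1)/12$.

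Problems of this kind are a main source of interest in special values of modular $L$-functions. The estimates of Duke \cite{duke} and Ellenberg \cite{ellenberg} produce forms with non-zero special value, and hence quotients of modular Jacobians of rank $0$. The method of Mazur \cite{mazur} and Kamienny \cite{kamienny} then excludes points which reduce to a cusp. We follow this plan when $E$ has multiplicative reduction at $p$, taking our forms from the work of Borisov and Gunnells \cite{bg}.

The real difficulty is good reduction, where no $q$-expansion is available. There we use the values of a division polynomial on $E[p]$ to build many elements of $\Q(\mu_p)$ which generate $p$-th powers of ideals. Kummer's logarithmic derivatives, familiar from the first case of Fermat's equation, turn these into about $p/2$ equations on the reduction of $E$. A residue computation and a zero estimate in the manner of Shidlovskii \cite{shidlovskii} show that the equations are inconsistent. The elements in question are values of modular units \cite{kl}, so the argument is a relative of Mazur's Eisenstein descent. It was prompted in part by Yap's proof of uniform boundedness \cite{yap}, which applies a reciprocity law to modular functions with CM divisor.

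\section*{Theorem statements}

We call a number field \emph{totally ramified at $p$} if it has a single prime above $p$, with residue field $\F_p$.

\begin{thm}
Suppose $p\geq 59$. Let $K$ be a number field totally ramified at $p$, and let $E/K$ be an elliptic curve with $E[p]\subset E(K)$. Then
\begin{itemize}
\item $[K:\Q]>p(p-1)/12$;
\item if $E$ has good ordinary reduction at the prime above $p$, then $p$ divides $[K:\Q]$.
\end{itemize}
\label{th:main}
\end{thm}

\begin{proof}
The second assertion is the combination of Propositions \ref{pr:cubic} and \ref{pr:notcubic}. The first follows from the second, Lemma \ref{le:reduction}, and Proposition \ref{pr:mult}.
\end{proof}

The case $K=\Q(\mu_p)$ answers Merel's question.

\begin{cor}
There is an elliptic curve over $\Q(\mu_p)$ all of whose $p$-torsion points are rational if and only if $p=2$, $3$ or $5$. Equivalently, for $p\geq 7$ every point of $X(p)$ defined over $\Q(\mu_p)$ is a cusp.
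\end{cor}

\begin{proof}
Theorem \ref{th:main} covers $p\geq 59$, and \eqref{eq:known} covers $7\leq p\leq 53$.
\end{proof}

The constant $1/12$ cannot be replaced by $1$. For $p=67$ and $163$, the ray class field of conductor $p$ of $\Q(\sqrt{-p})$ is totally ramified at $p$, has degree $p(p-1)$, and carries a CM curve with rational $p$-torsion. For every $p$, moreover, the curve $y^2=x^3+1$ acquires its $p$-torsion in degree $O(p^2)$. One may ask, in the spirit of \cite{hs}, whether $[K:\Q]\gg p^2$ holds with no hypothesis on ramification. We do not prove this. For general $K$, the trace in \eqref{eq:taylor} below mixes several different curves in characteristic $p$, and our zero estimate handles only one.

\section*{Proof of the main result}

Throughout, $p$, $K$ and $E$ are as in Theorem \ref{th:main}. Write $F=\Q(\mu_p)$ and $d=[K:F]$. Let $\pp$ and $v$ be the places of $F$ and $K$ above $p$, and let $\Tr$ and $\Nm$ be the trace and norm from $K_v$ to $F_\pp$. Fix a primitive $p$-th root of unity $\zeta$, and for $k\in\F_p^\times$ let $\sigma_k$ be the automorphism of $F_\pp$ sending $\zeta$ to $\zeta^k$.

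The first step is to limit the possible reduction types.

\begin{lem}
If $d\leq p/12$, then $E$ has split multiplicative or good ordinary reduction at $v$.
\label{le:reduction}
\end{lem}

\begin{proof}
If $j(E)$ is not integral at $v$, then $E$ is the twist of a Tate curve by a character of order at most $2$. Galois acts through this character on a quotient of $E[p]$, so the character is trivial.

Otherwise $E$ acquires good reduction over an extension of $K_v$ of degree at most $6$. Suppose the reduction is supersingular. Then the $p^2-1$ non-zero points of $E[p]$ lie in the formal group, and the valuations of their parameters add up to the valuation of $p$. This gives $p^2-1\leq 6(p-1)d$, which is false. So the reduction is ordinary. The inertia group of $K_v$ acts on the reduced curve by automorphisms which fix a point of order $p$. A non-trivial automorphism has at most $4$ fixed points, so inertia acts trivially, and $E$ has good reduction over $K_v$.
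\end{proof}

\medskip

We next dispose of multiplicative reduction. Let $\cS\subset S_2(\Gamma_1(p))$ be the span of the newforms $f$ with $L(f,1)\neq 0$. Let $X$ be the model of $X_1(p)$ over $\Q$ which classifies embeddings of $\mu_p$ in elliptic curves, so that the cusp $\infty$ is rational, and let $J$ be its Jacobian. By Kato's theorem \cite[Cor.~14.3]{kato}, the differentials $f\,dq/q$ with $f\in\cS$ come from a quotient of $J$ which has only finitely many rational points.

When $d=1$, a single newform in $\cS$ would be enough for what follows. In general we need more.

\begin{lem}
For each integer $n$ with $1\leq n\leq p/12$, there is a form $f_n\in\cS\cap\Z[[q]]$ with $f_n=q^n+O(q^{n+1})$.
\label{le:forms}
\end{lem}

\begin{proof}
For $0<a<p$, consider the weight $1$ Eisenstein series on $\Gamma_1(p)$
\[
s_a=\frac12-\frac ap+\sum_{m\geq1}q^m\sum_{k\mid m}\left(1_{k\equiv a\,(p)}-1_{k\equiv -a\,(p)}\right).
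\]
Its first non-constant term is $\pm q^{\min(a,p-a)}$. The diamond operators act by $\dia{k}s_a=s_{a/k}$, with indices read modulo $p$.

Each product $s_as_b$ is the sum of an Eisenstein series and an element of $\cS$. This is the easy half of the main theorem of \cite{bg}. Indeed, the $s_a$ span the same space as the Eisenstein series $E_\chi$ attached to odd characters modulo $p$. Rankin's unfolding shows that the Petersson product of $E_\chi E_{\chi'}$ with a newform $f$ is a multiple of $L(\bar f,1)L(\bar f\otimes\chi,1)$. The operator
\[
\eta=(T_2-1-2\dia2)(T_2-2-\dia2)
\]
kills the Eisenstein series of weight $2$, so $\eta(s_as_b)\in\cS$.

For $a=1$ and $a=4n-1$, put $S_a=s_a-2s_{a+4}+s_{a+8}$. The constant terms cancel, and since $8n+6<p$ we have $S_a\in q^a+q^{a+1}\Z[[q]]$. Because $a$ is odd,
\[
\dia2S_a=s_{a'}-2s_{a'+2}+s_{a'+4},\qquad \dia4S_a=s_{a''}-2s_{a''+1}+s_{a''+2},
\]
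where $a'=(p+a)/2$ and $a''$ is $(p+a)/4$ or $(3p+a)/4$. These two series also lie in $\Z[[q]]$. They vanish to order at least $(p-a-8)/2$ and $(p-a-8)/4$ respectively.

Now let $g=S_1S_{4n-1}=q^{4n}+\cdots$. Then $\dia2g$ vanishes to order at least $p-2n-8>2n$, and $\dia4g$ vanishes to order greater than $n$. By the formula for $T_2$ on $q$-expansions, $a_m(\eta g)-a_{4m}(g)$ is an integer combination of the $a_k(g)$ and $a_k(\dia2g)$ with $k\leq 2m$ and of the $a_k(\dia4g)$ with $k\leq m$. So $f_n=\eta g$ has the required form.
\end{proof}

Suppose now that $d\leq p/12$ and that $E$ is a Tate curve over $K_v$. Since $E[p]$ is rational, the Tate parameter is $t^p$ for some $t\in K_v$. For $i\in\Z/p\Z$, let $C_i\subset E[p]$ be the subgroup generated by $\zeta^it$. This subgroup is defined over $K$, and so is the embedding $\mu_p\to E[p]$ given by Tate's uniformization. Thus $E/C_i$, together with the image of $\mu_p$, defines a point $y_i\in X(K)$. Over $K_v$, it is the point with parameter $q=\zeta^it$ in the open unit disc around $\infty$.

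Let $f=\sum a_nq^n$ lie in $\cS\cap\Z[[q]]$. The $p$-adic abelian integral of $f\,dq/q$ is a homomorphism $J(\overline\Q_p)\to\overline\Q_p$, and it vanishes on $J(\Q)$. On an open disc it is computed by termwise integration (see \cite[\S3]{stoll}). We apply it to the trace to $\Q$ of $y_i-\infty$. As $v$ is the only place above $p$, all the conjugates of $y_i$ lie in the disc. Writing $\tau_n=\Tr(t^n)$, we get
\[
\sum_{k\in\F_p^\times}\sum_{n\geq1}\frac{a_n}{n}\,\zeta^{kin}\sigma_k(\tau_n)=0 .
\]
Multiplying by $\zeta^{-i}$ and summing over $i$ leaves only the terms with $kn\equiv1\pmod p$. So
\begin{equation}
\sum_{p\nmid n}\frac{a_n}{n}\,\sigma_{1/n}(\tau_n)=0.
\label{eq:trace}
\end{equation}

Let $\fa$ be the ideal generated by $\tau_1,\dots,\tau_d$ in the ring of integers of $F_\pp$. It is non-zero, by Newton's identities. The characteristic polynomial of $t$ over $F_\pp$ has all its lower coefficients in $\pp$, so by induction $\tau_n\in\pp\fa$ for every $n>d$. Let $n\leq d$ be the largest index for which $\tau_n$ generates $\fa$, and take $f=f_n$. Then the first term of \eqref{eq:trace} generates $\fa$, while all the others lie in $\pp\fa$. This is impossible, and we conclude:

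\begin{prop}
If $d\leq p/12$, then $E$ does not have split multiplicative reduction at $v$.
\label{pr:mult}
\end{prop}

\medskip

We come to the case of good ordinary reduction. The global input is a classical property of one of Kummer's logarithmic derivatives.

The ring of integers of $F_\pp$ is $\Z_p[\varpi]$, where $\varpi^{p-1}=-p$. Modulo $p$ it becomes $\F_p[\varpi]/(\varpi^{p-1})$. The truncated logarithm
\[
\Log(1+\theta)=\sum_{k=1}^{p-2}(-1)^{k-1}\theta^k/k
\]
is a homomorphism from $1+\varpi\overline\Z_p$ to $\overline\Z_p/p$. Let $\ell:F_\pp^\times\to\F_p$ be the homomorphism which kills $\varpi$ and $\mu_{p-1}$, and which sends $\beta\in1+\varpi\Z_p[\varpi]$ to the coefficient of $\varpi^{p-2}$ in $\Log\beta$. Then $\ell(\sigma_k\beta)=k^{p-2}\ell(\beta)$.

\begin{lem}
If $\beta\in F^\times$ generates the $p$-th power of a fractional ideal, then $\ell(\beta)=0$.
\label{le:kummer}
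\end{lem}

\begin{proof}
The group of such $\beta$, modulo $p$-th powers, is an extension of $\mathrm{Cl}(F)[p]$ by $\mathcal O_F^\times/\mathcal O_F^{\times p}$. It suffices to show that neither of these has a non-zero part on which $\sigma_k$ acts by $k^{p-2}$. The units modulo $p$-th powers are generated by $\zeta$ and by real units, on which the characters are $k\mapsto k$ and even characters respectively. For the class group, Herbrand's theorem \cite[Th.~6.17]{washington} says that such a part can exist only if $p$ divides the Bernoulli number $B_2=1/6$.
\end{proof}

Assume that $E$ has good ordinary reduction $\bar E/\F_p$ at $v$, and that $p\nmid d$. Choose an equation $y^2=x^3+a_4x+a_6$ over $K$ with good reduction at $v$. Let $\partial=2y\,d/dx$ be the invariant derivation.

Let $z$ be the formal logarithm of $E$, as a series in $-x/y$, truncated after the term of degree $p-1$. It is a $v$-integral local parameter at the origin $O$, and it is an odd function. In this parameter the group law is addition up to terms of degree at least $p$, and
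\begin{equation}
\partial z=1+O(z^{p-1}),\qquad x=z^{-2}+O(z^2).
\label{eq:z}
\end{equation}
Pick a basis $P,Q$ of $E[p]$ with $Q$ in the kernel of reduction. Then $z(Q)$ is $\varpi$ times a unit. The reduction $\bar P$ has order $p$, so by Hasse's bound $\bar E(\F_p)$ is the cyclic group generated by $\bar P$.

Let $r>0$ be a primitive root modulo $p$, and let $\psi$ be the $r$-th division polynomial of $E$. For $1\leq j\leq p-3$, define
\[
\beta_j=\prod_{b=1}^{p-1}\prod_{c=0}^{p-1}\psi(bP+cQ)^{c\,b^j}\in K^\times .
\]

\begin{lem}
The ideal generated by $\beta_j$ is a $p$-th power.
\label{le:ideal}
\end{lem}

\begin{proof}
Each factor is a unit at $v$, because $b\bar P$ and $rb\bar P$ are non-zero. Let $w$ be a finite place not above $p$, and let $\lambda_w$ be the N\'eron local height. For non-zero $R\in E[p]$ we have
\[
w(\psi(R))=\lambda_w(rR)-r^2\lambda_w(R)+\tfrac{r^2-1}{12}\,w(\Delta_E);
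\]
see \cite[Ch.~VI]{silverman} for this and for the following values of $\lambda_w$. If $E$ has potentially good reduction at $w$, then $\lambda_w(R)=0$. Otherwise $E$ becomes a Tate curve over $\overline K_w$, with parameter $q_w$ say. If $R$ is represented by $q_w^{i/p}$ times a $p$-th root of unity, with $0\leq i<p$, then $\lambda_w(R)=\frac12B_2(i/p)\,w(q_w)$, where $B_2$ is the second Bernoulli polynomial.

In either case, the integer $w(\psi(R))$ depends only on the value at $R$ of some non-zero linear form on $E[p]\cong\F_p^2$. The polynomial $c\,b^j$ vanishes when $b=0$. It has degree at most $p-2$, so it sums to zero over every affine line in $\F_p^2$. Hence $w(\beta_j)\equiv0\pmod p$.
\end{proof}

By Lemmas \ref{le:kummer} and \ref{le:ideal}, we have $\ell(\Nm\beta_j)=0$. We now compute this quantity locally. The ratio $\psi(bP+cQ)/\psi(bP)$ is congruent to $1$ modulo $\varpi$, and $z(cQ)\equiv c\,z(Q)\pmod p$. So Taylor's formula gives
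\begin{equation}
\Log\Nm\frac{\psi(bP+cQ)}{\psi(bP)}\equiv\sum_{k=1}^{p-2}\frac{c^k}{k!}\Tr\left(z(Q)^k\,(\partial^k\log\psi)(bP)\right)\pmod p.
\label{eq:taylor}
\end{equation}
In particular, for fixed $b$, the value $\ell(\Nm\psi(bP+cQ))$ is a polynomial in $c$ of degree at most $p-2$. Since $K_v/F_\pp$ is totally ramified, the trace of an integer of $K_v$ reduces to $d$ times its residue. As $p\nmid d$, the coefficient of $c^{p-2}$ is therefore a non-zero constant, independent of $b$, times
\[
\phi(b)=(\partial^{p-2}\log\psi)(b\bar P)\in\F_p .
\]
Multiplying by $c$ and summing over $\F_p$ picks out this coefficient, up to sign. Thus
\begin{equation}
\sum_{b\in\F_p^\times}b^j\phi(b)=0\qquad(1\leq j\leq p-3).
\label{eq:moments}
\end{equation}

Let $W$ be the function $\partial^{p-4}x$ on $\bar E$. It is odd, so we can write
\[
W(b\bar P)=\sum_{\substack{1\leq k\leq p-2\\ k\ \mathrm{odd}}}w_kb^k\qquad(b\in\F_p^\times).
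\]
From the identity $\partial^2\log\psi=r^2x-r^2x\circ[r]$ we obtain
\[
\phi(b)=r^2W(b\bar P)-r^{p-2}W(rb\bar P)=\sum_k w_k\,(r^2-r^{k-1})\,b^k .
\]
By \eqref{eq:moments}, every term with $k\geq3$ vanishes. Since $r$ is a primitive root, the factor $r^2-r^{k-1}$ is non-zero unless $k=3$. This gives the following constraint on $\bar E$.

\begin{prop}
Suppose that $E$ has good ordinary reduction at $v$ and that $p\nmid d$. Then $\bar E(\F_p)$ has order $p$, and there are $w_1,w_3\in\F_p$ such that
\begin{equation}
W(b\bar P)=w_1b+w_3b^3\qquad\text{for all } b\in\F_p^\times .
\label{eq:cubic}
\end{equation}
\label{pr:cubic}
\end{prop}

For $p=5$ the condition \eqref{eq:cubic} would be vacuous, as it should be.

\medskip

What is left is to show that \eqref{eq:cubic} cannot hold. From here on we work on an arbitrary elliptic curve $\bar E/\F_p$ with exactly $p$ rational points, and we write $g'$ for $\partial g$.

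Let $A=\F_p[x,y]$ be the ring of functions regular away from $O$. For $g\in A$, let $\deg g$ be the order of its pole at $O$; every non-negative degree other than $1$ occurs. For a Laurent series $g$ in $z$, let $\Res g$ be the residue at $O$ of $g\,dx/2y$. Then $\Res$ vanishes on $A$ and on all derivatives.

The trace of Frobenius is $1$, so the Hasse invariant is $1$, which means that $\partial^p=\partial$. Thus $\partial^{p-1}x-x$ is killed by $\partial$, and so is the $p$-th power of an element of $A$. Its degree is at most $p+1$, so it is a constant $e$. That is,
\begin{equation}
W'''=x+e .
\label{eq:W3}
\end{equation}
Also, $(p-3)!=-1/2$ in $\F_p$, so \eqref{eq:z} shows that $W=\frac12z^{2-p}+O(1)$.

Let $\pi$ be the Frobenius endomorphism, and put $V=1-\pi$. This is a separable isogeny with kernel $\bar E(\F_p)$, and composition with $V$ commutes with $\partial$. Put $\xi=x\circ V$. Since $z\circ\pi=z^p$, we have
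\begin{equation}
\xi-x=-z^px'+O(z^{2p-4}).
\label{eq:xi}
\end{equation}

Let $h$ be a function with divisor $\sum_{R\in\bar E(\F_p)}(R)-p(O)$, and set $Z=h'/h$. This is an odd function. It has a simple pole of residue $1$ at each rational point, including $O$, and no other poles. So translation by a rational point $R$ changes $Z$ by a constant $\nu(R)$, and $\nu:\bar E(\F_p)\to\F_p$ is a homomorphism. (Compare Semaev's construction \cite{semaev}.) It is non-zero, for otherwise $Z$ would descend along $V$ to a function with a single simple pole.

The derivative $Z'$ does descend along $V$, and its poles show that $Z'=-(\xi+e_1)$ for a constant $e_1$. Comparing $\partial^pZ=\partial Z$ with \eqref{eq:W3} gives $e_1=e$. Therefore
\begin{equation}
Z'=-(\xi+e),\qquad Z=z^{-1}-ez+O(z^3).
\label{eq:Z}
\end{equation}

\begin{lem}
The functions
\[
H_1=Z^2-\xi,\qquad H_3=Z^4-6Z^2\xi-4Z\xi'-3\xi^2
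\]
are regular outside $\bar E(\F_p)$. At $R\in\bar E(\F_p)$ they have at most simple poles, with residues $2\nu(R)$ and $4\nu(R)^3$ respectively.
\label{le:H}
\end{lem}

\begin{proof}
Translation by $R$ fixes $\xi$ and replaces $Z$ by $Z+\nu$, where $\nu=\nu(R)$. It therefore replaces $H_1$ by $\nu^2+2\nu Z+H_1$, and it replaces $H_3$ by
\[
\nu^4+4\nu^3Z+6\nu^2H_1+4\nu\,(Z^3-3Z\xi-\xi')+H_3 .
\]
Using \eqref{eq:Z} and $\xi=z^{-2}+O(z^2)$, one checks that $H_1$, $H_3$ and $Z^3-3Z\xi-\xi'$ are all regular at $O$.
\end{proof}

Now suppose that \eqref{eq:cubic} holds. By Lemma \ref{le:H}, some combination $H=\alpha_1H_1+\alpha_3H_3$ with $\alpha_1,\alpha_3\in\F_p$ has residue $W(R)$ at every non-zero rational point $R$. Then $WZ-H$ lies in $A$, and so
\begin{equation}
\Res(ZWg''')=\Res(Hg''')=-\Res(gH''')\qquad\text{for all } g\in A.
\label{eq:res}
\end{equation}
The point is that, although $W$ has a pole of order $p-2$, the left-hand side can be expressed through functions with poles of bounded order.

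Take $g\in A$ with $\deg g\leq p-5$, and put $G=Wg''-W'g'+W''g$. This is an element of $A$ of degree at most $2p-5$. By \eqref{eq:W3} we have $Wg'''=G'-(x+e)g$. We integrate by parts and use \eqref{eq:Z}, the vanishing of $\Res((x+e)G)$, and \eqref{eq:xi}:
\begin{align*}
\Res(ZWg''')&=\Res((\xi+e)G)-\Res((x+e)Zg)\\
&=\Res((\xi-x)G)-\Res((x+e)Zg)\\
&=-\Res(x'z^pG)-\Res((x+e)Zg).
\end{align*}
Let $u=z^pW=\frac12z^2+O(z^p)$. Since $\partial$ kills $z^p$, we have $z^pG=ug''-u'g'+u''g$. Integrating by parts again,
\[
\Res(x'z^pG)=\Res\left(g\,(ux'''+3u'x''+3u''x')\right)=\Res\left(g\,(\tfrac12z^2x'''+3zx''+3x')\right).
\]
The last equality holds because the two expressions multiplying $g$ differ by $O(z^{p-5})$. Returning to \eqref{eq:res}, we find that the series
\[
\Xi_0=H'''-(x+e)Z-\tfrac12z^2x'''-3zx''-3x'
\]
satisfies $\Res(g\,\Xi_0)=0$ whenever $g\in A$ and $\deg g\leq p-5$.

The series $\Xi_0$ has a pole of order at most $3$. Choose $a\in A$ of degree at most $3$ so that $\Xi=\Xi_0-a$ has at most a simple pole and no constant term. We still have $\Res(g\,\Xi)=0$ for the same $g$. Taking $g=1$ shows that $\Xi$ has no pole. If $\Xi$ vanished to exact order $m$ with $1\leq m\leq p-6$, then a function $g$ of degree $m+1$ would give a non-zero residue. So
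\begin{equation}
\Xi=O(z^{p-5}).
\label{eq:vanish}
\end{equation}

To see that this is too much vanishing, let $\zz$ and $\ZZ$ be indeterminates over $\F_p(\bar E)$, and extend $\partial$ by
\[
\partial\zz=1,\qquad\partial\ZZ=-(x+e).
\]
Give $\zz$ weight $0$, give $\ZZ$ weight $1$, and give $g\in A$ weight $\deg g$. Then $\partial$ raises weights by at most $1$. Let $\ev$ be the substitution $\zz\mapsto z$, $\ZZ\mapsto Z$. By \eqref{eq:z}, \eqref{eq:xi} and \eqref{eq:Z}, if $\Phi\in A[\zz,\ZZ]$ has weight at most $\kappa$, then
\begin{equation}
\ev(\partial\Phi)-\partial\ev(\Phi)=O(z^{p-2-\kappa}).
\label{eq:commute}
\end{equation}

Let $\tilde H\in A[\ZZ]$ be obtained from $H$ by writing $\ZZ,x,x'$ in place of $Z,\xi,\xi'$. It has weight at most $4$, and $\ev(\tilde H)=H+O(z^{p-5})$. Put
\[
\Phi=\partial^3\tilde H-(x+e)\ZZ-\tfrac12\zz^2x'''-3\zz x''-3x'-a .
\]
This has weight at most $7$. It lies in the $A$-module with basis $1,\zz,\zz^2,\ZZ,\ZZ^2,\ZZ^3$, which is stable under $\partial$. The six coordinates of $\partial^i\Phi$ thus have degree at most $7+i$. From \eqref{eq:vanish} and \eqref{eq:commute} we get
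\begin{equation}
\ev(\partial^i\Phi)=O(z^{p-8-i})\qquad(i\geq0).
\label{eq:small}
\end{equation}

Let $\mathcal N$ be the $\F_p(\bar E)$-vector space spanned by all the $\partial^i\Phi$. It is stable under $\partial$, and it has a basis $\Phi,\partial\Phi,\dots,\partial^{s-1}\Phi$ for some $s\leq6$. The derivation $\Psi=\partial^p-\partial$ kills $\F_p(\bar E)$, it kills $\ZZ$ by \eqref{eq:W3}, and it sends $\zz$ to $-1$. Hence
\[
\Psi^2\Phi=-x'''=-24xy\neq0,
\]
and it follows that $1\in\mathcal N$.

Consider the $s\times6$ matrix of coordinates of our basis, and let $D\in A$ be a non-zero $s\times s$ minor. By Cramer's rule,
\[
D=\sum_{i<s}D_i\,\partial^i\Phi,
\]
where each $D_i$ is, up to sign, a minor which omits the row of $\partial^i\Phi$. Its degree is at most $(7+8+\dots+12)-(7+i)=50-i$. Applying $\ev$ and using \eqref{eq:small}, we obtain $D=O(z^{p-58})$. When $p\geq59$, this says that the non-zero function $D$ has no poles and vanishes at $O$, which is absurd. We have arrived at the following.

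\begin{prop}
Suppose $p\geq59$, and let $\bar E/\F_p$ be an elliptic curve whose group of rational points has order $p$ and generator $\bar P$. Then \eqref{eq:cubic} fails for every choice of $w_1,w_3\in\F_p$.
\label{pr:notcubic}
\end{prop}

With this, Theorem \ref{th:main} is proved.

\begin{thebibliography}{99}

\bibitem{ag} S. Allen and T. Genao, Uniform bounds on the level of cyclotomic division fields of elliptic curves, arXiv:2511.23381.

\bibitem{bg} L. Borisov and P. Gunnells, Toric modular forms and nonvanishing of $L$-functions, \emph{J. Reine Angew. Math.} 539 (2001), 149--165.

\bibitem{duke} W. Duke, The critical order of vanishing of automorphic $L$-functions with large level, \emph{Invent. Math.} 119 (1995), 165--174.

\bibitem{ellenberg} J. S. Ellenberg, On the error term in Duke's estimate for the average special value of $L$-functions, \emph{Canad. Math. Bull.} 48 (2005), 535--546.

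\bibitem{gl} E. Gonz\'alez-Jim\'enez and \'A. Lozano-Robledo, Elliptic curves with abelian division fields, \emph{Math. Z.} 283 (2016), 835--859.

\bibitem{hs} M. Hindry and J. Silverman, Sur le nombre de points de torsion rationnels sur une courbe elliptique, \emph{C. R. Acad. Sci. Paris} 329 (1999), 97--100.

\bibitem{kamienny} S. Kamienny, Torsion points on elliptic curves and $q$-coefficients of modular forms, \emph{Invent. Math.} 109 (1992), 221--229.

\bibitem{kato} K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, \emph{Ast\'erisque} 295 (2004), 117--290.

\bibitem{kl} D. Kubert and S. Lang, \emph{Modular Units}, Springer, 1981.

\bibitem{mazur} B. Mazur, Rational isogenies of prime degree, \emph{Invent. Math.} 44 (1978), 129--162.

\bibitem{merel} L. Merel, Sur la nature non-cyclotomique des points d'ordre fini des courbes elliptiques, with an appendix by E. Kowalski and P. Michel, \emph{Duke Math. J.} 110 (2001), 81--119.

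\bibitem{merelstein} L. Merel and W. Stein, The field generated by the points of small prime order on an elliptic curve, \emph{Int. Math. Res. Not.} 2001, no.~20, 1075--1082.

\bibitem{rebolledo} M. Rebolledo Hochart, Corps engendr\'e par les points de 13-torsion des courbes elliptiques, \emph{Acta Arith.} 109 (2003), 219--230.

\bibitem{semaev} I. Semaev, Evaluation of discrete logarithms in a group of $p$-torsion points of an elliptic curve in characteristic $p$, \emph{Math. Comp.} 67 (1998), 353--356.

\bibitem{shidlovskii} A. B. Shidlovskii, \emph{Transcendental Numbers}, de Gruyter, 1989.

\bibitem{silverman} J. Silverman, \emph{Advanced Topics in the Arithmetic of Elliptic Curves}, Springer, 1994.

\bibitem{stoll} M. Stoll, Uniform bounds for the number of rational points on hyperelliptic curves of small Mordell--Weil rank, \emph{J. Eur. Math. Soc.} 21 (2019), 923--956.

\bibitem{washington} L. Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed., Springer, 1997.

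\bibitem{yap} J. W. Yap, A new proof of Merel's uniform boundedness theorem, arXiv:2611.39721.

\end{thebibliography}

\end{document}
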